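\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}

\title[Resonances and the classical escape function]%
{Weyl asymptotics for resonances\\ and the classical escape function}
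\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be an $n+1$ dimensional manifold, Euclidean near infinity,
with trapped set of measure zero. We prove that after adding a
suitable smooth Gaussian potential, the resonances near the real axis
almost surely obey a Weyl law, and that their rescaled widths are
distributed as the reciprocals of the sojourn times of geodesics. We
also show that for a generic trapping metric, discs of any radius
tending to infinity contain at least $r^{n-o(1)}$ resonances along a
sequence of centres $r$. Hence fractal Weyl bounds for smooth metrics
do not extend from strips to logarithmic regions. This answers a
question of Dyatlov and Guillarmou.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

In this paper, we find the leading asymptotics of the number of
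\emph{resonances} near the real axis, and the distribution of their
imaginary parts, for random smooth perturbations of a manifold which
is Euclidean near infinity. The answer is given by the \emph{escape
function} $\mu(\mc T(t))$, the volume of the trajectories which stay in
the interaction region for time $t$. Dyatlov--Guillarmou~\cite{DG2}
used this function to bound the remainder in the asymptotics of the
scattering phase, and Dyatlov--Galkowski~\cite{DyGa} used it to bound
the number of resonances in strips from above. We show that it is the
leading coefficient of a Weyl law, so that it can be recovered from
the resonances~-- see Theorem~\ref{t:weyl}. The only dynamical
assumption is that the trapped set has measure zero.

In odd dimensions, \cite[Theorem~2]{DG2} also bounds the remainder for
the scattering phase by the number of resonances in discs of radius
$c\log r$ centred at $r$. That paper leaves open whether, for smooth
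metrics with hyperbolic trapping, this number satisfies the fractal
bound known for discs of fixed radius. We show that it does not. The
bound fails for generic metrics as soon as the radius tends to
infinity, however slowly~-- see Theorem~\ref{t:generic}.

\subsection{Random potentials~-- a Weyl law for the widths}

Let $(M,g)$ be a connected complete Riemannian manifold of dimension
$n+1\geq 2$. We assume that the complement of a compact set is
isometric to $\{x\in\rr^{n+1}; |x|>R_0-\eta_0\}$, where $0<\eta_0<R_0$.
We put $|x|:=R_0-\eta_0$ on the rest of $M$ and $N:=\{|x|\leq R_0\}$.
Let $g^t$ be the geodesic flow on $S^*M$, $\mu$ the Liouville measure,
and $K$ the \emph{trapped set}, that is the union of the bounded
trajectories. As in~\cite{DG2}, define
\[
\mc T(t):=\{q\in S^*N;\ g^t(q)\in S^*N\}.
\]
The \emph{sojourn time} $\ell(q)\in[0,\infty]$ is the total time spent
in $N$ by the geodesic through $q$.

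Let $\Delta_g\geq0$ be the Laplacian and $V$ a real bounded potential
supported in $N$. We denote by $\Res(\Delta_g+V)$ the set of poles,
with multiplicity, of the continuation of
$(\Delta_g+V-\lambda^2)^{-1}$ from $\Im\lambda>0$ across the positive
real axis to the quadrant $\Re\lambda>0$, $\Im\lambda\leq0$. (The
convention of~\cite{DG2} is the complex conjugate one.)

We next define the random potential. Let $\Omega$ be either the
interior of $N$ or the collar $\{R_0-\eta_0<|x|<R_0\}$. Fix
$\beta\in C_0^\infty((-1,1);[0,1])$ equal to $1$ near $0$. For each
$j\geq j_0$, with $j_0$ large, take a maximal $2^{-j-1}$-separated
subset $\{x_{j,i}\}_i$ of
$\{x\in\Omega;\dist(x,\partial\Omega)\geq 2^{1-j}\}$. Put
\begin{equation}
  \label{e:V}
V:=\sum_{j\geq j_0}2^{-jk_j}\sum_i X_{j,i}\beta_{j,i},\qquad
\beta_{j,i}(x):=\beta\big(2^j\dist(x,x_{j,i})\big).
\end{equation}
Here the $X_{j,i}$ are independent standard real Gaussians, and $(k_j)$
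is a nondecreasing sequence of positive integers such that
\begin{equation}
  \label{e:kj}
k_j\to\infty,\qquad k_{2j}/k_j\to1.
\end{equation}
Almost surely $V\in C_0^\infty(M)$ and $\supp V\subset\overline\Omega$.
The part of $V$ at frequency $r$ has size about $e^{-\omega(r)}$, where
\[
\omega(r):=k_j\log r\quad\text{for }2^j\leq r<2^{j+1}.
\]
%
\begin{theo}
  \label{t:weyl}
Assume that $\mu(K)=0$. There is a sequence $k_j^*\to\infty$ with the
following property. If $(k_j)$ satisfies~\eqref{e:kj} and
$k_j\leq k_j^*$, then almost surely, for all $t>0$, as $r\to\infty$,
\begin{equation}
  \label{e:weyl}
\sum_{\substack{\rho\in\Res(\Delta_g+V)\\ 2\leq\Re\rho\leq r}}
\Big(1-\frac{t|\Im\rho|}{\omega(\Re\rho)}\Big)_+
=\frac{r^{n+1}}{(n+1)(2\pi)^{n+1}}\big(\mu(\mc T(t))+o(1)\big).
\end{equation}
\end{theo}
%
Thus the law holds whenever $k_j$ grows slowly enough. The potential is
one function, which does not depend on the frequency. We have
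$\mu(\mc T(t))=\int_{S^*N}(1-t/\ell)_+\,d\mu$ by~\eqref{e:santalo}
below. Both sides of~\eqref{e:weyl}, divided by $t$, are convex in
$1/t$, so we can differentiate and obtain
%
\begin{cor}
  \label{c:count}
Under the assumptions of Theorem~\ref{t:weyl}, almost surely, for each
$t>0$ with $\mu(S^*N\cap\{\ell=t\})=0$,
\[
\sharp\Big\{\rho;\ 2\leq\Re\rho\leq r,\
|\Im\rho|\leq\frac{\omega(\Re\rho)}t\Big\}
=\frac{r^{n+1}}{(n+1)(2\pi)^{n+1}}
\big(\mu(S^*N\cap\{\ell>t\})+o(1)\big).
\]
\end{cor}
%
In other words, each unit cell of phase space over $N$ carries one
resonance, of width $\omega/\ell$. This is the width predicted by
Sabine's law for a wave which runs along a geodesic of length $\ell$ and
is reflected at its ends with amplitude $e^{-\omega}$. As $t\to0$, the
coefficient tends to the Weyl constant of the Dirichlet problem in $N$.
As $t\to\infty$, it decays at the classical escape rate. If $g$ has
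curvature $-1$ near $K$ and $\dim_HK=2\delta+1$, this rate is $n-\delta$
(see~\cite[Appendix~B]{DG1}), so the resonances determine $\delta$.

In that case, the formal choice $t=\log r$ in~\eqref{e:weyl} gives the
power $r^{1+\delta}$ of the fractal Weyl conjecture. We do not prove
that conjecture: here $t$ is fixed, and the resonances which we count
lie outside every fixed strip, up to $o(r^{n+1})$ of them.

\subsection{Relation with fractal Weyl bounds}

If the flow is hyperbolic on $K$, then by
Sj\"ostrand--Zworski~\cite{SZ2}, for each fixed $c$,
\begin{equation}
  \label{e:fwl}
\sharp\{\rho\in\Res(\Delta_g);\ |\rho-r|\leq c\}=\mc O(r^m)
\quad\text{if }2m+1>\dim_MK,
\end{equation}
where $\dim_M$ is the Minkowski dimension. Let $\mc X$ be the Fr\'echet
space of real smooth functions supported in $\overline\Omega$, and put
$g_\phi:=e^{2\phi}g$. We show
%
\begin{theo}
  \label{t:generic}
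Let $\sigma(r)>0$ be any function tending to infinity as $r\to\infty$.
For all $\phi$ in a residual subset of $\mc X$, either $g_\phi$ has
empty trapped set, or
\begin{equation}
  \label{e:generic}
\limsup_{r\to\infty}\frac{\log\sharp\{\rho\in\Res(\Delta_{g_\phi});\
|\rho-r|<\sigma(r)\}}{\log r}\geq n.
\end{equation}
\end{theo}
%
There is no assumption on $\mu(K)$ in this theorem. Now let $\Omega$ be
the collar and let $\phi$ be small. The spheres in the collar stay
strictly convex, so $g_\phi$ and $g$ have the same trapped set and
coincide near it. Taking $\sigma(r)=\sqrt{\log r}$, we get
%
\begin{cor}
  \label{c:log}
Let $g$ have a nonempty hyperbolic trapped set. There are metrics
arbitrarily $C^\infty$ close to $g$, and equal to $g$ outside of the
collar, for which
\[
\sharp\{\rho;\ |\rho-r|\leq c\log r\}=\mc O(r^\alpha)
\]
is false for every $c>0$ and every $\alpha<n$.
\end{cor}
%
These metrics satisfy~\eqref{e:fwl}, and their scattering phase has a
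power saving remainder by~\cite[Theorem~1]{DG2}. That remainder
therefore cannot be deduced from the resonance criterion
of~\cite[Theorem~2]{DG2}.

\subsection{Previous results}

Asymptotics for the number of resonances were obtained by
Zworski on the line~\cite{Zw1} and for radial potentials with a
jump~\cite{Zw2}. Christiansen~\cite{Ch} introduced plurisubharmonic
functions to treat generic potentials. This method gave maximal order
of growth~\cite{CH}, and asymptotics in large discs and sectors for
generic potentials supported in a ball~\cite{DV,DN}; see
Cunningham~\cite{Cu1} for recent results in this direction,
and~\cite{Cu2} for a study of logarithmic regions. These asymptotics do
not resolve the widths at the scale considered here.

The closest result to Theorem~\ref{t:weyl} is due to
Sj\"ostrand~\cite{Sj3}. For semiclassical potentials in a strictly
convex domain, with $h$-dependent random perturbations vanishing to
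finite order at the boundary, he showed that the total number of
resonances in a rectangle of height $ch^{2/3}$ is given with high
probability by the Dirichlet Weyl law. He asks there for almost sure
asymptotics in the non-semiclassical case, and for perturbations with a
$C_0^\infty$ profile. Theorem~\ref{t:weyl} is a result of this kind,
and it also gives the distribution of the widths. Sabine laws which
bound the location of resonances in transmission problems were proved by
Galkowski~\cite{Ga}. For Ruelle resonances, the idea that smooth but
not very regular perturbations create many resonances appears in
J\'ez\'equel~\cite{Je}.

Our upper bound follows the escape function method of
Sj\"ostrand~\cite{Sj1}, with the logarithmic weights of~\cite{Ma,SZ2}.
For the lower bound, the passage from singular values to determinants,
and the use of complex symmetry for multiplicative perturbations, go
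back to Hager--Sj\"ostrand~\cite{HS} and Sj\"ostrand~\cite{Sj2}. The
main new step is Proposition~\ref{p:replace}: a potential can increase
the determinant as much as an arbitrary symmetric operator, with a loss
only on the singular values which are actually used. The probabilistic
argument combines averaging in the complex domain, as in
Herman~\cite{He}, the exponential integrability of subharmonic
functions, as in Goldstein--Schlag~\cite{GS}, and the rotation of two
independent Gaussians due to Maurey and Pisier~\cite{Pi}.

\section{Semiclassical estimates in logarithmic regions}
\label{s:semi}

We write $d:=n+1$, $L:=\log(1/h)$, and use the spectral parameter
\[
\zeta=h\lambda=E-ih\sigma,\qquad E\in[1/2,3].
\]
We refer to~\cite{Zw3} and~\cite[Appendix~E]{DZ} for semiclassical
pseudodifferential operators. The generator of the unit speed geodesic
flow on $T^*M\setminus0$ is denoted by $X$. A \emph{shell} is a set
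$\{r\leq|x|\leq r'\}$ with $R_0-\eta_0<r<r'<R_0$.

Let $\nu$ be the symplectic measure on the space of geodesics with
$0<\ell<\infty$, so that $d\mu=d\nu\,ds$, and put
$\nu_t:=\nu\{t<\ell<\infty\}$. If $\mu(K)=0$, then by Poincar\'e
recurrence almost every geodesic escapes in both directions, and
\begin{equation}
  \label{e:santalo}
\mu(\mc T(t))=\int(\ell-t)_+\,d\nu=\int_{S^*N}(1-t/\ell)_+\,d\mu
=\int_t^\infty\nu_{t'}\,dt'.
\end{equation}

\subsection{Complex scaling and determinants}

Fix $R_1>R_0$ and put $N_1:=\{|x|\leq R_1\}$. Take a smooth radial
function $\Phi$ which vanishes on $N_1$, satisfies $0<\Phi''\leq1/10$
outside of $N_1$, and is quadratic near infinity. We restrict
$h^2\Delta_g$ to the contour $x+i\nabla\Phi(x)$ and conjugate by the
square root of the Jacobian. The resulting operator $P_\theta$ on
$L^2(M)$ equals $h^2\Delta_g$ on $N_1$, and on the end
\[
P_\theta=-h^2\operatorname{div}\big((I+i\Phi'')^{-2}\nabla\big)+h^2q_\theta
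\]
with $q_\theta$ bounded. For real bounded $V$ supported in $N$, the
eigenvalues of $P_\theta+h^2V$ near the positive real axis are the
numbers $(h\rho)^2$, $\rho\in\Res(\Delta_g+V)$, with
multiplicities~\cite{SZ1},~\cite[\S4.5]{DZ}.

The operator $P_\theta$ is \emph{symmetric}, by which we mean equal to
its transpose with respect to $\int uv\,d\mathrm{vol}_g$. Integration by
parts gives
\begin{equation}
  \label{e:sector}
-\tfrac12\Re\langle P_\theta u,u\rangle-Ch^2\|u\|^2\leq
\Im\langle P_\theta u,u\rangle\leq Ch^2\|u\|^2.
\end{equation}
If $p_\theta$ is the principal symbol, then $p_\theta-E^2$ is elliptic
outside of $\Sigma_E:=\{|x|\leq R_1,\ |\xi|=E\}$. Let
$q\in C_0^\infty(T^*M)+\rr$ be real and positive on $\Sigma_E$. The
elliptic estimate and G\aa rding's inequality give, for $\zeta=E+o(1)$
and small $h$,
\begin{equation}
  \label{e:garding}
\Re\langle\Op(q)u,u\rangle\geq c\|u\|^2-C\|(P_\theta-\zeta^2)u\|\,\|u\|.
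\end{equation}

Let $Q\geq0$ be a real self-adjoint pseudodifferential operator of rank
$\mc O(h^{-d})$, with compactly supported symbol, which is elliptic on
$\Sigma_E$ for all $E\in[1/2,3]$. It can be obtained by cutting off a
function of the semiclassical Laplacian on a closed manifold containing
$N_1$. Then $P_\theta-iQ-\zeta^2$ is elliptic for $\zeta$ in a fixed
complex neighbourhood $\mc D$ of $[1/2,3]$. For an operator $B$ with
$\|B\|=\mc O(h^{3/2})$, possibly depending holomorphically on $\zeta$,
put
\[
\begin{gathered}
\til R_B:=(P_\theta+B-iQ-\zeta^2)^{-1}=\mc O(1),\qquad
R_B:=(P_\theta+B-\zeta^2)^{-1},\\
F(\zeta,B):=\det(I+iQ\til R_B),\qquad
\Theta_B:=R_B-\til R_B=-iR_BQ\til R_B.
\end{gathered}
\]
The function $F$ is holomorphic in $\zeta\in\mc D$ and in $B$. Its zeros
are, with multiplicities, the points where $P_\theta+B-\zeta^2$ is not
invertible. The rank of $\Theta_B$ is $\mc O(h^{-d})$. We use the
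following standard facts.
\begin{enumerate}
\item[(F1)] $|F|\leq e^{Ch^{-d}}$ and $\|R_B\|\leq e^{Ch^{-d}}/|F|$.
\item[(F2)] If $\Im\zeta\geq h$, then $\|R_B\|\leq C/\Im\zeta$
by~\eqref{e:sector}. Since $1/F=\det(I-iQR_B)$, we then have
$|F|\geq(\Im\zeta/C)^{Ch^{-d}}$.
\item[(F3)] By (F1), (F2) and the Poisson--Jensen formula, $F$ has
$\mc O(h^{-d})$ zeros in each compact subset of $\mc D$. For small $|y|$,
\[
\int_{1/2}^3\big|\log|F(E+iy,B)|\big|\,dE\leq Ch^{-d}.
\]
\item[(F4)] $\partial_s\log F(\zeta,B+sB')|_{s=0}=\Tr(\Theta_BB')$. If
$B'$ has finite rank, then
\[
\frac{F(\zeta,B+B')}{F(\zeta,B)}=\frac{\det(I+B'R_B)}{\det(I+B'\til R_B)}.
\]
\end{enumerate}

\subsection{Upper bound using an escape function}

Fix $\eps>0$ and constants $C_\alpha$. We say that a real function $W$
supported in $N$ is \emph{admissible} if
\[
|\partial^\alpha W|\leq C_\alpha h^{-1/2-(1-\eps)|\alpha|}
\quad\text{for all }\alpha.
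\]
All estimates below are uniform in such $W$. Symbols which lose
$h^{-1+\eps}$ with each $x$-derivative, and nothing with each
$\xi$-derivative, have a calculus whose expansions gain $h^\eps$ at each
step, see~\cite[\S3]{DyZa}. In particular, multiplication by $W$ does
not enlarge wavefront sets.
%
\begin{lem}
  \label{l:weights}
Let $G\in C_0^\infty(T^*M;\rr)$ and let $\hat G$ be a compactly
supported self-adjoint quantization of $G$. If $W$ is admissible, then
\begin{equation}
  \label{e:conj}
e^{-L\hat G}(P_\theta+h^2W)e^{L\hat G}
=P_\theta-ihL\Op(H_{p_\theta}G)+\mc O(h^{3/2})_{L^2\to L^2}.
\end{equation}
If $A\in\Psi^0$ is compactly supported and $G\leq b$ on $\WF(A)$, then
\begin{equation}
  \label{e:expG}
\|e^{L\hat G}A\|+\|Ae^{L\hat G}\|\leq Ch^{-b-1/10}.
\end{equation}
\end{lem}
\begin{proof}
For $m\geq1$ we have $\ad_{\hat G}^mP_\theta=\mc O(h^m)$ and
$\ad_{\hat G}^mW=\mc O(h^{-1/2+m\eps})$. The norms of $e^{\pm L\hat G}$
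are polynomially bounded, so Taylor's formula to a high order
gives~\eqref{e:conj}. If $f$ is a smooth step function supported in
$(b,\infty)$ and equal to $1$ on $[b+1/10,\infty)$, then
$f(\hat G)A$ and $Af(\hat G)$ are $\mc O(h^\infty)$ by the functional
calculus. This gives~\eqref{e:expG}.
\end{proof}
%
The upper bound in Theorem~\ref{t:weyl} is deterministic, and it holds
for complex potentials as well. This will be used in the proof of the
lower bound.
%
\begin{prop}
  \label{p:upper}
Assume that $\mu(K)=0$. Fix $a,t>0$ and an interval $I\subset[1/2,3]$.
Let $B=h^2(W+W')$, where $W$ is admissible, and $W'$ is a complex
function supported in $N$ with $\|W'\|_\infty\leq h^{at}$. Then the
zeros $\zeta_j$ of $F(\cdot,B)$ satisfy
\[
(2\pi h)^d\sum_{\Re\zeta_j\in I}\Big(1+\frac{\Im\zeta_j}{ahL}\Big)_+
\leq\big(\mu(\mc T(t))+\mu(S^*(N_1\setminus N))\big)\int_IE^n\,dE+o(1).
\]
\end{prop}
\begin{proof}
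Let $\kappa$ be a smooth compactly supported function on the space of
geodesics with $0<\ell<\infty$, such that $0\leq\kappa\leq\min(1,t/\ell)$.
By~\eqref{e:santalo}, we can make $\int_{S^*N}(1-\kappa)\,d\mu$ as close
to $\mu(\mc T(t))$ as we wish. Let $s$ be the signed time from the
midpoint of the passage through $N$, and put $G=\kappa s$ on $S^*M$.
Extend $G$ homogeneously of degree $0$ and cut it off away from
$\bigcup_E\Sigma_E$. Then $XG=\kappa$ on each $\Sigma_E$ and
$|G|\leq t/2$ over $N$. We apply Lemma~\ref{l:weights} to $aG$.
By~\eqref{e:expG}, the conjugate of $h^2W'$ is $\mc O(h^{3/2})$, so
\[
\til P:=e^{-aL\hat G}(P_\theta+B)e^{aL\hat G}
=P_\theta-iahL\Op(H_{p_\theta}G)+\mc O(h^{3/2}).
\]

Let $\zeta_1,\dots,\zeta_m$ be the zeros which contribute to the sum. By
(F2) and (F3), $|\Im\zeta_j|\leq ahL$ and $m=\mc O(h^{-d})$. Restrict
$\til P$ to the sum of the corresponding generalized eigenspaces. In a
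suitable orthonormal basis $e_j$, the restriction is a matrix
$T=\operatorname{diag}(\zeta_j^2)+U$ with $U$ strictly upper
triangular. We claim that the $e_j$ are quasimodes on average.
By~\eqref{e:sector}, for $C'$ large the Hermitian matrix
$D:=C'hL-\Im T$ satisfies
\[
0\leq D\leq\tfrac12\Re T+ChL,\qquad \Tr D\leq ChLm.
\]
The off-diagonal part of $D$ is $-\Im U$, and
$\|\Re U\|_\HS=\|\Im U\|_\HS$. Therefore
\[
\|D\|_\HS^2\leq\tfrac12\Tr(D\Re U)+C\Tr D\leq\tfrac12\|D\|_\HS^2+ChLm.
\]
It follows that $\|U\|^2_\HS\leq ChLm$, and hence
\begin{equation}
  \label{e:avquasi}
\sum_j\|(P_\theta-\zeta_j^2)e_j\|=o(h^{-d}).
\end{equation}

Put $E_j=\Re\zeta_j$. Taking the imaginary part of
$\zeta_j^2=\langle\til Pe_j,e_j\rangle$ and using~\eqref{e:sector}, we get
\[
1+\frac{\Im\zeta_j}{ahL}\leq
\Re\Big\langle\Op\Big(1-\frac{H_{p_\theta}G}{2E_j}\Big)e_j,e_j\Big\rangle+o(1).
\]
The symbol on the right equals $1-\kappa$ on $\Sigma_{E_j}$. Take a real
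$b\in C_0^\infty(T^*M)$ with $b^2>1-\kappa$ on
$\Sigma_I:=\bigcup_{E\in\overline I}\Sigma_E$. By~\eqref{e:garding}, the
right hand side is at most
\[
\|\Op(b)e_j\|^2+C\|(P_\theta-\zeta_j^2)e_j\|+o(1).
\]
By~\eqref{e:avquasi}, the sum over $j$ is at most
\[
\|\Op(b)\|_\HS^2+o(h^{-d})=(2\pi h)^{-d}\Big(\int b^2\,dxd\xi+o(1)\Big).
\]
We can make $\int b^2$ as close as we wish to
\[
\int_{\Sigma_I}(1-\kappa)\,dxd\xi=\int_IE^n\,dE\int_{S^*N_1}(1-\kappa)\,d\mu,
\]
which finishes the proof.
\end{proof}

\subsection{Singular values of the resolvent}

For a shell $S$, let $s_1\geq s_2\geq\dots$ be the singular values of
$\one_SR_B\one_S$. We bound them from below by gluing two resolvents.
The first one is the outgoing resolvent on $\rr^d$. Let $P^0_\theta$ be
the operator $P_\theta$ for the Euclidean space.
%
\begin{lem}
  \label{l:ext}
Let $a\geq1$, $0\leq\sigma\leq aL$, and let $W$ be admissible on
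$\rr^d$. For small $h$, the operator
$R^0:=(P_\theta^0+h^2W-\zeta^2)^{-1}$ exists and
$\|R^0\|\leq h^{-C_1a}$, where $C_1\geq1$ depends only on $R_1$. Moreover
$\chi R^0A=\mc O(h^\infty)$ if, for some $r$, the cutoff $\chi$ is
supported in $\{|x|<r\}$ and $\WF(A)$ is a compact subset of
\[
\{r<|x|<R_1,\ x\cdot\xi>0,\ 1/4<|\xi|<4\}.
\]
\end{lem}
\begin{proof}
Let $\psi_1,\psi_2$ be nondecreasing smooth step functions supported in
$(r,\infty)$ and $(0,\infty)$, such that
$G_1:=\psi_1(|x|)\psi_2(x\cdot\xi/|\xi|)$ equals $1$ on $\WF(A)$. For
$\Lambda\geq0$, let $G$ be $(a+1)x\cdot\xi/|\xi|+\Lambda G_1$, cut off
outside of $\{|x|\leq R_1,\ 1/4\leq|\xi|\leq4\}$. Then $XG\geq a+1$ on
$\Sigma_E$. Let $\til P$ be the conjugated operator~\eqref{e:conj}.
By~\eqref{e:sector},
\[
\Im\langle(\til P-\zeta^2)u,u\rangle\leq
-hL\Re\langle\Op(H_{p_\theta}G-2Ea)u,u\rangle+Ch^{3/2}\|u\|^2.
\]
Together with~\eqref{e:garding}, this gives
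$\|u\|\leq Ch^{-1}\|(\til P-\zeta^2)u\|$. The operator has index zero,
so it is invertible. The choice $\Lambda=0$ gives the bound on $R^0$.
For general $\Lambda$, \eqref{e:expG} gives
$\|\chi R^0A\|\leq C_\Lambda h^{\Lambda-C_1a}$.
\end{proof}
%
The second one is the $L^2$ resolvent of the self-adjoint operator
$P:=h^2(\Delta_g+W)$. For $\sigma\geq1$,
\begin{equation}
  \label{e:int}
R^-:=(P-\zeta^2)^{-1}=-\frac ih\int_0^\infty e^{is(P-\zeta^2)/h}\,ds,
\qquad\|R^-\|\leq h^{-1}.
\end{equation}
For bounded $s$, the group $e^{isP/h}$ moves wavefront sets backwards
along geodesics at speed $2|\xi|$. Indeed, its Dyson series in $hW$ has
$m$-th term $\mc O(h^{m/2})$, and each term has this property by Egorov's
theorem. Suppose that $f$ is polynomially bounded and microlocalized on
a compact subset of $\{|\xi|=E\}$, and that the backward geodesics of
length $t$ from this set do not meet $\supp\chi$. Since
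$|e^{-is\zeta^2/h}|=e^{-2E\sigma s}$, we obtain, using also elliptic
regularity,
\begin{equation}
  \label{e:intdecay}
\|\chi R^-f\|_{H^1_h}\leq Ch^{-1}e^{-\sigma t}\|f\|+\mc O(h^\infty).
\end{equation}
%
\begin{prop}
  \label{p:sing}
Fix $\eps'>0$, $a\geq1$ and $0<t\leq T$, and put $J_0:=2C_1+T+4$. There
is a shell $S$ with the following property. Let $B=h^2(W+W'')$, where
$W$ is admissible, and $W''$ is supported in $N$ with
$\|W''\|_\infty\leq h^{J_0a}$. If $h$ is small, $L/t\leq\sigma\leq aL$
and $F(\zeta,B)\neq0$, then
\[
s_m\geq e^{\sigma t}\quad\text{for }m\leq(E/2\pi h)^n(\nu_t-\eps').
\]
\end{prop}
\begin{proof}
To prove uniformity, it suffices to argue along sequences $h\to0$ for
which $E$ converges. Choose a compact set $Z$ of geodesics with
$t<\ell<\infty$ and $\nu(Z)>\nu_t-\eps'/2$. For small $\eta>0$, put
\[
r_i:=R_0-(8-i)\eta,\qquad S:=\{r_1\leq|x|\leq r_7\},\qquad
S':=\{r_2\leq|x|\leq r_3\}.
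\]
Each geodesic near $Z$ spends a time greater than $t$ in $\{|x|<r_1\}$.
It then crosses $S$ outwards along a straight \emph{exit segment} of
length at most $C_Z\eta$.

We first construct a normed space $\mc V\subset C^\infty(S)$ of dimension
at least $(E/2\pi h)^n(\nu_t-\eps')$, whose unit vectors $v$ are
microlocalized on these exit segments, with $|\xi|=E$, and satisfy
\begin{equation}
  \label{e:beams}
(h^2\Delta-\zeta^2)v=\mc O(h^\infty),\quad
\|v\|_{H^2_h(S)}\leq h^{-1/10},\quad
\|v\|_{L^2(S')}\geq h^{1/10}.
\end{equation}
Given an exit segment, take orthonormal coordinates $(y_1,y')$ with the
$y_1$ axis along it and the origin in the middle of $S'$. Nearby lines
are parametrized by their intersection $y'$ with $\{y_1=0\}$ and their
direction $(\sqrt{1-|\xi'|^2},\xi')$, and $d\nu=dy'd\xi'$. Consider a
closed box $\mc Q\times\Xi$ in this chart, where $\mc Q$ is a cube of
side $q$ and both factors are much smaller than $\eta$. Let $\varphi$ be
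a cutoff equal to $1$ on $\mc Q$, and $\psi$ a cutoff equal to $1$ near
$E\Xi$, both supported close to these sets. Put
\begin{equation}
  \label{e:box}
v:=e^{iy_1\sqrt{\zeta^2-|hD_{y'}|^2}/h}\psi(hD_{y'})\Big(\varphi(y')
\sum_{\substack{l\in\mathbb Z^n\\2\pi hl/q\in E\Xi}}c_le^{2\pi il\cdot y'/q}\Big).
\end{equation}
This is an exact solution of $(h^2\Delta-\zeta^2)v=0$. The number of
coefficients is $(E/2\pi h)^n(\nu(\mc Q\times\Xi)+o(1))$, and
$\|v|_{y_1=0}\|$ is comparable to $\|c\|_{\ell^2}$. The modulus of the
Fourier multiplier lies between $e^{\pm C\sigma|y_1|}$. For
$|y_1|\leq2C_Z\eta$ it therefore lies between $h^{\pm1/20}$, if $\eta$
is small depending on $a$. By non-stationary phase, $v$ is
microlocalized there on the lines of a slightly larger box. We cut $v$
off in $y_1$, at a place where these lines are outside of $S$, and
restrict it to $S$. Then~\eqref{e:beams} holds for $\|c\|_{\ell^2}=1$.

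Now cover all of $Z$, except for a set of measure $\eps'/4$, by finitely
many disjoint boxes close to $Z$. The functions from different boxes can
be taken microlocally disjoint, so they are almost orthogonal. Their
span is the required space $\mc V$.

We next turn $v$ into an outgoing quasimode. Take radial cutoffs
$\chi,\chi_\pm$ such that $\chi$ is supported in $\{r_1<|x|<r_6\}$ and
equal to $1$ near $\{r_2\leq|x|\leq r_5\}$, and
\[
\begin{aligned}
\chi_+&=0\text{ for }|x|\leq r_3,&\qquad \chi_+&=1\text{ for }|x|\geq r_4,\\
\chi_-&=1\text{ for }|x|\leq r_6,&\qquad \chi_-&=0\text{ for }|x|\geq r_7.
\end{aligned}
\]
Assume first that $W''=0$. Write
$(P_\theta+B-\zeta^2)(\chi v)=f_-+f_++f_0$, where $f_-$ and $f_+$ are the
parts of $[h^2\Delta,\chi]v$ supported in $\{|x|<r_2\}$ and
$\{|x|>r_5\}$, and $f_0=h^2W\chi v+\mc O(h^\infty)$. Then
$f_\pm=\mc O(h^{9/10})$ and $f_0=\mc O(h^{7/5})$, and all three functions
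are microlocalized on the exit segments. Define $R^0$ using a potential
equal to $W$ for $|x|\geq r_1$, and put
\[
u:=\chi v-\chi_+R^0f_+-\chi_-R^-(f_-+f_0).
\]
Then
\[
f:=(P_\theta+B-\zeta^2)u
=-[h^2\Delta,\chi_+]R^0f_+-[h^2\Delta,\chi_-]R^-(f_-+f_0)
\]
is supported in $S$. Lemma~\ref{l:ext} and~\eqref{e:intdecay} give
$\|f\|\leq Ch^{9/10}e^{-\sigma t}$. On $S'$ we have $\chi_+=0$ and
$R^-f_0=\mc O(h^{2/5})$. Also $R^-f_-=\mc O(h^{9/10})$ on $S'$,
by~\eqref{e:intdecay} and since $e^{-\sigma t}\leq h$. Therefore
\[
\|\one_SR_Bf\|\geq\|u\|_{L^2(S')}\geq\tfrac12h^{1/10}\geq e^{\sigma t}\|f\|.
\]
The map $v\mapsto f$ is linear and injective, and the min-max principle
gives the result.

If $W''\neq0$, we include it in $R^0$, $R^-$ and $f_0$. By a Neumann
series, this changes the terms above by
$\mc O(h^{(J_0-2C_1)a-1})=\mc O(h^3e^{-\sigma t})$, which does not affect
the estimates.
\end{proof}
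%
When $\sigma$ grows slowly, we use trajectories of logarithmic length.
%
\begin{lem}
  \label{l:long}
Assume that $K\neq\emptyset$, $B=0$, $E\to1$, $\sigma\to\infty$,
$\sigma\leq L$, and $F(\zeta,0)\neq0$. Fix $\eps\in(0,1/4)$. There is a
shell $S$ such that for each $A$ and all small $h$, we have
$s_m\geq h^{-A}$ for $m\leq2h^{-n+\eps}$.
\end{lem}
\begin{proof}
The set of points of $S^*M$ which escape in forward time is open,
nonempty, and not all of $S^*M$. Approaching its boundary, we find
geodesics which leave $N$ after arbitrarily long times. A limit of their
exit points lies on a geodesic $\gamma$ which escapes forwards and is
trapped backwards. Before its exit, $\gamma$ stays in
$\{|x|\leq R_0-\eta_0\}$.

We repeat the previous proof with $W=0$, $a=1$, and a single box centred
at $\gamma$, with sides and cutoffs at scale $h^{\eps_1}$, where
$\eps_1=\eps/(3n)$. The dimension of the space~\eqref{e:box} is at least
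$ch^{-n+2\eps/3}$. Its elements are microlocalized, in the sense of the
class $\Psi_{\eps_1}$, within $Ch^{\eps_1}$ of the exit segment of
$\gamma$ with $|\xi|=E$. We now use Egorov's theorem for logarithmic
times~\cite[\S3]{DG1}: if $c>0$ is small and $0\leq s\leq cL$, then
conjugation by $e^{isP/h}$ takes a compactly microlocalized operator in
$\Psi_{\eps_1}$ to one in $\Psi_{1/3}$, and transports its microsupport
by the flow. For small $c$ the transported set stays within $o(1)$ of
$\gamma$. Thus~\eqref{e:intdecay} holds with $t=cL$. Since
$\sigma\to\infty$, we get $f=\mc O(h^\infty)$, while
$\|u\|_{L^2(S')}\geq\frac12h^{1/10}$ as before.
\end{proof}

\section{Asymptotics of resonances for random potentials}
\label{s:random}

\subsection{Large values of the determinant}

Large singular values of $R_B$ allow us to increase $|F|$ by a small
finite rank perturbation. We show here that a potential can do the same.
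A \emph{net of width $\varrho$} over a shell is a family of functions
$\beta_i=\beta(|x-x_i|/\varrho)$ such that the balls $U_i=B(x_i,\varrho)$
cover the shell with bounded overlap. For $w\in\cc^D$ we write
$|w|=\max|w_i|$.
%
\begin{prop}
  \label{p:replace}
Let $S,S_1,S_2$ be shells, each contained in the interior of the next,
and let $0<\alpha\leq1$. Let
\[
B(w)=B_0+\sum_{i=1}^Dw_i\alpha_i\beta_i
\]
be multiplication operators of norm $\mc O(h^{3/2})$ for $|w|\leq1$.
Assume that the $\beta_i$ include two nets over $S_2$:
\begin{itemize}
\item one of width in $[h/(2L),h/L]$, with $\alpha_i\geq\alpha$;
\item one of width in $[h^{d+4}/2,h^{d+4}]$, with
$\alpha_i\geq\exp(-h^{-1/2})$.
\end{itemize}
Suppose that $|F(\zeta,B_0)|\geq\exp(-h^{-d-2})$, let $s_i$ be the
singular values of $\one_SR_{B_0}\one_S$, and let $m\leq h^{-d}$. For
small $h$, there exists $w^*$ with $|w^*|\leq1$ such that
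\begin{gather}
  \label{e:gain}
|F(\zeta,B(w^*))|\geq\tfrac14|F(\zeta,B_0)|\prod_{i\leq m}(1+h^{3d+4}\alpha s_i),\\
  \label{e:resbound}
\|\one_SR_{B(w^*)}\one_S\|\leq Ch^{-2d-3}/\alpha.
\end{gather}
\end{prop}
\begin{proof}
The operator $\one_SR_{B_0}\one_S$ is compact and symmetric. By the
Takagi decomposition~\cite{GP}, its kernel is $\sum s_ie_i(x)e_i(y)$ with
$e_i$ orthonormal in $L^2(S)$. Let $B'$ be the symmetric operator with
kernel $h^{3d+4}\alpha\sum_{i\leq m}\bar e_i(x)\bar e_i(y)$, and put
$f(w):=F(\zeta,B(w)+B')$. By (F4),
\begin{equation}
  \label{e:f0}
|f(0)|\geq\tfrac12|F(\zeta,B_0)|\prod_{i\leq m}(1+h^{3d+4}\alpha s_i).
\end{equation}
We shall find a point $w^*$ at which $|f|$ is at least as large, and at
which the resolvent is small enough for $B'$ to be removed.

Put $\Lambda_0:=4h^{-d-2}$ and let $w^*$ maximize $|f(w)|e^{-\Lambda_0|w|}$
over $|w|\leq1$. Then $|f(w^*)|\geq|f(0)|$, and $|w^*|\leq1/2$ by (F1).
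Hence $|f(w^*+w)|\leq e|f(w^*)|$ for $|w|\leq1/\Lambda_0$, and Cauchy's
estimates give
\[
|\partial_i\partial_{i'}\log f(w^*)|\leq C\Lambda_0^2.
\]
Let $R,\til R,\Theta$ be the operators attached to $B(w^*)+B'$. They are
symmetric. By (F4),
\[
\partial_i\partial_{i'}\log f(w^*)=-\alpha_i\alpha_{i'}
\Tr(\Theta\beta_i\Theta\beta_{i'}+\Theta\beta_i\til R\beta_{i'}
+\til R\beta_i\Theta\beta_{i'}).
\]
Since $\Theta$ has rank $\mc O(h^{-d})$, its kernel $\Theta(x,y)$
satisfies
\begin{equation}
  \label{e:hess}
\Big|\iint\Theta(x,y)^2\beta_i(x)\beta_{i'}(y)\,dxdy\Big|\leq
\frac{C\Lambda_0^2}{\alpha_i\alpha_{i'}}+Ch^{-d/2}\|\Theta\|_{L^2(U_i\times U_{i'})}.
\end{equation}

We use this to prove the following claim. Let $S'\subset S''$ be two
consecutive shells among $S,S_1,S_2$. Consider one of the two nets, of
width $\varrho$ and with $\alpha_i\geq\alpha'$, where $\alpha'\leq1$. Then
\begin{equation}
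  \label{e:claim}
\|\Theta\|_{L^2(S''\times S'')}\leq e^{h^{1/4}/\varrho}
\quad\Longrightarrow\quad
\|\Theta\|_{L^2(S'\times S')}\leq C\varrho^{-d}\Lambda_0/\alpha'.
\end{equation}
Put $\Lambda:=1/(L\varrho)\geq1/h$ and
\[
\vartheta(x,y):=e^{-\Lambda\dist(x,S')-\Lambda\dist(y,S')},\qquad
\mc M:=\|\vartheta\Theta\|_{L^2(S''\times S'')}.
\]
Fix a shell $\hat S$ strictly between $S'$ and $S''$. By the hypothesis
of~\eqref{e:claim}, the complement of $\hat S\times\hat S$ contributes at
most $1$ to $\mc M^2$. In the variable $x\in S''$ we have the equation
\[
(h^2\Delta+B(w^*)-\zeta^2)\Theta=-iQ\til R-B'\Theta.
\]
The Hilbert--Schmidt norm of $Q\til R$ is $\mc O(h^{-d/2})$. The operator
$B'$ is bounded and supported in $S\times S$, where the weight does not
depend on $x$. The Caccioppoli inequality and the symmetry of $\Theta$
then give, on a neighbourhood of $\hat S\times\hat S$,
\[
\|\vartheta\nabla_{x,y}\Theta\|_{L^2}\leq C\Lambda(\mc M+h^{-d/2}).
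\]
On each product $U=U_i\times U_{i'}$, comparing $\Theta$ with its mean by
the Poincar\'e inequality yields
\[
\|\Theta\|_{L^2(U)}^2\leq C\Big|\iint\Theta^2\beta_i\beta_{i'}\Big|
+C\varrho^2\|\nabla\Theta\|^2_{L^2(U)}.
\]
The weight $\vartheta$ varies by a bounded factor on $U$. We multiply by
$\vartheta^2$, use~\eqref{e:hess}, and sum over the $\mc O(\varrho^{-2d})$
products which meet $\hat S\times\hat S$. This gives
\[
\mc M^2\leq1+C\varrho^{-2d}(\Lambda_0/\alpha')^2+Ch^{-d/2}\varrho^{-d}\mc M
+CL^{-2}(\mc M^2+h^{-d}),
\]
and~\eqref{e:claim} follows.

By (F1), $\|\Theta\|_\HS\leq\exp(2h^{-d-2})$. We can thus
apply~\eqref{e:claim} to $S_1\subset S_2$ and the finer net, which gives
$\|\Theta\|_{L^2(S_1\times S_1)}\leq\exp(2h^{-1/2})$. This in turn allows
us to apply~\eqref{e:claim} to $S\subset S_1$ and the coarser net. We get
\[
\|\one_SR\one_S\|\leq Ch^{-2d-3}/\alpha.
\]
The trace norm of $B'$ is at most $h^{2d+4}\alpha$. A Neumann series now
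gives~\eqref{e:resbound}, and (F4) gives
$F(\zeta,B(w^*))=(1+\mc O(h))f(w^*)$. Together with~\eqref{e:f0}, this
proves~\eqref{e:gain}.
\end{proof}

\subsection{Averaging and concentration}

We need two facts of potential theory. For a function $v$ on $\cc^D$ and
$y\in\rr$, put
\[
\langle v\rangle_y:=(2\pi)^{-D}\int_{[0,2\pi]^D}
v\big(\cos(\theta_1+iy),\dots,\cos(\theta_D+iy)\big)\,d\theta.
\]
%
\begin{lem}
  \label{l:psh}
Let $Y$ be large, and let $v\geq0$ be plurisuperharmonic on
$\{|w|<e^{2Y}\}$. Then:\\
1) $\langle v\rangle_0\leq2\langle v\rangle_Y$, and
$\langle v\rangle_Y\leq(1-Ce^{-Y})^{-D}v(w^*)$ for all $|w^*|\leq1$.\\
2) If $v\leq A$, $\eps>0$, and $\theta$ is uniformly distributed on
$[0,2\pi]^D$, then
\[
\mathbb P\big(|v(\cos\theta)-v(-\sin\theta)|>\eps\big)\leq Ce^{-c\eps Y},
\]
where $C,c>0$ depend only on $A$.
\end{lem}
\begin{proof}
For each $\theta$, the function
$v_\theta(\tau):=v(\cos(\theta_1+\tau),\dots,\cos(\theta_D+\tau))$ is
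superharmonic on the cylinder
$\rr/2\pi\mathbb Z+i[-2Y,2Y]$. Its means over horizontal circles are
concave in $\Im\tau$. Hence $\langle v\rangle_y$ is concave and
nonnegative on $[0,2Y]$, which gives the first inequality of 1).

Let $T_l$ be the Chebyshev polynomials. The harmonic measure of the
ellipse $\{\cos(\theta-iY)\}$, seen from $w\in\cc$, has the density
\[
1+2\sum_{l\geq1}\Big(\frac{\Re T_l(w)}{\cosh lY}\cos l\theta
+\frac{\Im T_l(w)}{\sinh lY}\sin l\theta\Big)
\]
with respect to $d\theta/2\pi$. For $|w|\leq1$ we have $|T_l(w)|\leq3^l$,
so the density is $1+\mc O(e^{-Y})$. Using this in each variable gives
the second inequality of 1).

If $v\leq A$, the circle means of $v_\theta$ have slope at most $A/Y$ in
absolute value on $[-Y,Y]$. The Riesz measure $\mathfrak m$ of $-v_\theta$
in $\{|\Im\tau|<Y\}$ therefore has mass at most $2A/Y$. The function
\[
v_\theta(\tau)+\int\log\big|2\sin\tfrac{\tau-\tau'}2\big|\,d\mathfrak m(\tau')
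\]
is harmonic in that region, and its $L^1$ norms on horizontal circles
are bounded. By Fourier expansion, it is constant on the real circle up
to $\mc O(e^{-Y/2})$. For real $\tau$, the kernel equals
$|\Im\tau'|/2+\log|1-qe^{\pm i\tau}|$ for some $q=q(\tau')$ with
$|q|\leq1$. The integral of
$\exp(\frac12|\log|1-qe^{i\tau}||)$ over the circle is bounded uniformly
in $q$. Jensen's inequality then gives a constant $c_\theta$ such that
\[
\int_0^{2\pi}e^{cY|v_\theta(\tau)-c_\theta|}\,d\tau\leq C.
\]
The set of $\tau$ with $|v_\theta(\tau)-v_\theta(\tau+\pi/2)|>\eps$ thus
has measure at most $Ce^{-c\eps Y/2}$. The law of $\theta$ is invariant
under adding $\tau$ to all coordinates, so 2) follows.
\end{proof}
%
We now prove the Weyl law in one frequency window.
%
\begin{prop}
  \label{p:window}
Assume that $\mu(K)=0$. Fix $t,\delta>0$ and
$0\leq\chi\in C_0^\infty((1/2,3))$. There exist $\eps,J,k_0>0$, and for
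each $k\geq k_0$ a number $h_0(k)>0$, with the following property. Let
$h<h_0(k)$, and let $(k_j)$ be a nondecreasing sequence of positive
integers such that
\begin{equation}
  \label{e:flat}
|k_j-k|\leq\eps k\quad\text{when }h^{-1/2}\leq2^j\leq h^{-J}.
\end{equation}
Then with probability at least $1-L^{-2}$, the quantity
\[
\mc Z:=(2\pi h)^d\sum_{\rho\in\Res(\Delta_g+V)}\chi(h\Re\rho)
\Big(1-\frac{t|\Im\rho|}{kL}\Big)_+
\]
differs by at most $\delta$ from $\mc Z_0:=\mu(\mc T(t))\int\chi(E)E^n\,dE$.
\end{prop}
\begin{proof}
Let $\eps>0$ be small. Below, the constants in $\mc O(\eps)$ depend only
on $M$, $t$ and $\chi$. Choose $R_1$ and $T>2t$ such that
$\mu(S^*(N_1\setminus N))\leq\eps$ and $\mu(\mc T(T))\leq\eps$. With $J_0$
from Proposition~\ref{p:sing}, put
\[
J:=d+5+2J_0/t,\quad Y:=(Jd+2d+2)L,\quad a:=k/t,\quad\sigma:=aL.
\]
We take $k_0$ large depending on $\eps$, $J$ and $t$, then fix
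$k\geq k_0$, and finally let $h\to0$.

\smallskip
\noindent\textbf{Complexification.}
Split~\eqref{e:V} as $V=W+W'+W''$, where the three terms contain the
indices with $2^j\leq h^{-1+\eps}$, with $h^{-1+\eps}<2^j\leq h^{-J}$, and
with $2^j>h^{-J}$. Outside of an event of probability $\mc O(h^\infty)$,
the coefficients in $W$ are bounded by $h^{-1/2}$ and those in $W''$ by
$2^j$. Then $W$ is admissible and
$\|W''\|_\infty\leq h^{Jk/2}\leq h^{J_0a}$. We condition on such $W$ and
$W''$.

Label the terms of $W'$ by $i=1,\dots,D$, where $D\leq Ch^{-Jd}$. Let $X$
be the vector of their coefficients and $X'$ an independent copy. Write
$X_i+\sqrt{-1}X_i'=\mathsf r_ie^{\sqrt{-1}\theta_i}$. With probability
$1-\mc O(h)$, all the radii satisfy
\begin{equation}
  \label{e:radii}
h^{Jd+1}\leq\mathsf r_i\leq h^{-1/2}.
\end{equation}
Fix such radii. The angles $\theta_i$ are independent and uniform. Let
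$W'(w)$ be obtained from $W'$ by replacing $X_i$ with $\mathsf r_iw_i$, and
put
\[
B(w):=h^2(W+W''+W'(w)).
\]
Then $w=\cos\theta$ corresponds to $X$, and $w=-\sin\theta$ to $-X'$.
By~\eqref{e:flat},
\begin{equation}
  \label{e:small}
\|W'(w)+W''\|_\infty\leq h^{(1-3\eps)k}\quad\text{for }|w|\leq e^{2Y}.
\end{equation}

Let $\psi(y)$ equal $(1+y)_+$ for $y\leq1$, be smooth for $y>-1$, and
vanish for $y\geq2$. Define
\[
\begin{split}
\mc N(w):=\frac{(2\pi h)^d}{2\pi h\sigma}\int\chi(E)\Big(&\log|F(E-ih\sigma,B(w))|\\
&+\int_1^2\psi''(y)\log|F(E+ih\sigma y,B(w))|\,dy\Big)dE.
\end{split}
\]
By (F2), the second term is pluriharmonic in $w$. Hence $\mc N$ is
plurisubharmonic. We pair $\Delta_\zeta\log|F|$ with
$\chi(\Re\zeta)\psi(\Im\zeta/h\sigma)$, and bound the term containing
$\chi''$ by (F3). This gives
\begin{equation}
  \label{e:Ncount}
\mc N(w)=(2\pi h)^d\sum_{F(\zeta,B(w))=0}\chi(\Re\zeta)
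\Big(1+\frac{\Im\zeta}{h\sigma}\Big)_++\mc O(h\sigma).
\end{equation}
In particular, $\mc N=\mc Z+o(1)$ for real $w$. By~\eqref{e:small} and
Proposition~\ref{p:upper}, applied with $(1-3\eps)t$ in place of $t$,
\begin{equation}
  \label{e:Nbounds}
-o(1)\leq\mc N(w)\leq\mc Z_0+C_2\eps\quad\text{for }|w|\leq e^{2Y},
\end{equation}
where $C_2$ depends only on $M$, $t$ and $\chi$.

\smallskip
\noindent\textbf{The mean value.}
Put $t_1:=(1+2\eps)t$. We apply Proposition~\ref{p:sing} to $B(0)$, with
$\eps'=\eps/T$, at the points of a fine partition of $[t_1,T]$. Let $S$ be
a shell containing all the resulting shells. For $\zeta=E-ih\sigma$ with
$F(\zeta,B(0))\neq0$, \eqref{e:santalo} gives
\begin{equation}
  \label{e:sumlog}
\begin{split}
\sum_{i\leq h^{-d}}\log^+(e^{-\sigma t_1}s_i)
&=\sigma\int_{t_1}^\infty\sharp\{i\leq h^{-d};\ s_i\geq e^{\sigma t'}\}\,dt'\\
&\geq\sigma(E/2\pi h)^n\big(\mu(\mc T(t))-\mc O(\eps)\big).
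\end{split}
\end{equation}
The family $B(w)$ contains the two nets required in
Proposition~\ref{p:replace}. By~\eqref{e:flat} and~\eqref{e:radii} we can
take $\alpha=h^{Jd+3}(h/2L)^{(1+\eps)k}$, and then
$h^{3d+4}\alpha\geq h^{(1+2\eps)k}=e^{-\sigma t_1}$.

By (F3), the condition $|F(\zeta,B(0))|\geq\exp(-h^{-d-2})$ holds for all
$E$ outside of a set of measure $\mc O(h^2)$. For these $E$ we take the
point $w^*$ of Proposition~\ref{p:replace}. For the remaining $E$ we take
$w^*=0$. We apply part 1) of Lemma~\ref{l:psh} to the function
$Ch^{-d}-\log|F(\zeta,B(w))|$ and the point $w^*$. Since
$De^{-Y}=\mc O(h^{2d+2})$, we obtain
\[
\begin{split}
\big\langle\log|F(\zeta,B(\cdot))|\big\rangle_Y\geq{}&\log|F(\zeta,B(0))|
+\sum_{i\leq h^{-d}}\log^+(e^{-\sigma t_1}s_i)\\
&-C-Ch^{2d+2}\big|\log|F(\zeta,B(0))|\big|,
\end{split}
\]
where the sum is omitted for the exceptional $E$. By the same lemma and
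(F2), the mean $\langle\cdot\rangle_Y$ of the pluriharmonic term of
$\mc N$ equals its value at $w=0$ up to $o(1)$. We integrate in $E$, and
use~\eqref{e:sumlog}, (F3) and~\eqref{e:Nbounds}. This gives
\[
\langle\mc N\rangle_Y\geq\mc N(0)+\mc Z_0-\mc O(\eps)\geq\mc Z_0-\mc O(\eps).
\]
The function $v:=\mc Z_0+C_2\eps-\mc N$ is plurisuperharmonic, nonnegative
and bounded. By Lemma~\ref{l:psh},
$\langle v\rangle_0\leq2\langle v\rangle_Y=\mc O(\eps)$.

\smallskip
\noindent\textbf{Concentration.}
We now average over the radii, and regard $\mc Z$ as a function of $X$.
The last estimate and Markov's inequality show that
$\mc Z(X)\geq\mc Z_0-\mc O(\eps)$ with probability at least $1/2$. The same
is true of $\mc Z(-X')$. By part 2) of Lemma~\ref{l:psh}, for some $c>0$,
\[
\mathbb P\big(|\mc Z(X)-\mc Z(-X')|>2\eps\big)\leq Ch^c.
\]
Since $X$ and $X'$ are independent, it follows that
$\mc Z(X)\geq\mc Z_0-\mc O(\eps)$ with probability at least $1-2Ch^c$. The
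upper bound is given by~\eqref{e:Nbounds}. It remains to choose $\eps$
small depending on $\delta$.
\end{proof}
%
\begin{proof}[Proof of Theorem~\ref{t:weyl}]
Enumerate the triples $(t,\delta,\chi)$ with $t,\delta$ rational and
$\chi$ in a countable dense family. Choose $k_j^*\to\infty$ so slowly that,
for large $j$, we have $2^{-j}<h_0(k)$ for each of the first $k_j^*$
triples and all integers $k_0\leq k\leq k_j^*$.

Let $(k_j)$ be as in the theorem, and fix a triple. For large $j$, the
condition~\eqref{e:flat} holds with $h=2^{-j}$ and $k=k_j$,
by~\eqref{e:kj}. By the Borel--Cantelli lemma, almost surely the
conclusion of Proposition~\ref{p:window} holds for all large $j$. We have
$\omega(\Re\rho)/(k_jL)\to1$ uniformly for $h\Re\rho\in[1/2,3]$. Moreover,
$\mc Z$ is monotone in $t$ and $\mc Z_0$ is continuous in $t$. Hence almost
surely, for all $t>0$, the measures
\[
(2\pi h)^d\sum_\rho\Big(1-\frac{t|\Im\rho|}{\omega(\Re\rho)}\Big)_+\delta_{h\Re\rho},
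\qquad h=2^{-j},
\]
converge vaguely on $(1/2,3)$ to $\mu(\mc T(t))E^n\,dE$. Summing over
dyadic intervals gives~\eqref{e:weyl}.
\end{proof}

\section{Resonances beyond strips for generic metrics}
\label{s:generic}

\subsection{Conformal perturbations}

Let $\phi$ be supported in the collar, and put $b:=(d-2)/2$. Then
\[
h^2\Delta_{g_\phi}-\zeta^2=e^{-(b+2)\phi}\big(h^2\Delta_g+B_\phi(\zeta)-\zeta^2\big)e^{b\phi},
\]
where
\begin{equation}
  \label{e:Bphi}
B_\phi(\zeta):=\zeta^2(1-e^{2\phi})-bh^2\Delta\phi+b^2h^2\,\nabla\phi\cdot\nabla\phi.
\end{equation}
For small real $\phi$, the zeros of $F(\zeta,B_\phi(\zeta))$ are thus the
numbers $h\rho$, $\rho\in\Res(\Delta_{g_\phi})$, with multiplicities. We
also use~\eqref{e:Bphi} for complex $\phi$.
%
\begin{prop}
  \label{p:conformal}
Let $K$, $\zeta$ and $\eps$ be as in Lemma~\ref{l:long}, let $l\geq2$, and
assume that $|F(\zeta,0)|\geq\exp(-h^{-d-2})$. For small $h$, there is a
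real $\phi$, compactly supported in the collar, such that
$\|\phi\|_{C^l}\leq h^{d+2}$ and
\[
\log|F(\zeta,B_\phi(\zeta))|\geq\log|F(\zeta,0)|+h^{-n+\eps}.
\]
\end{prop}
\begin{proof}
Let $k$ be large. In this proof, the exponents denoted by $C$ do not
depend on $k$. We apply Proposition~\ref{p:replace} with the shell $S$ of
Lemma~\ref{l:long}, with $B_0=0$ and $m=\lceil h^{-n+\eps}\rceil$, and with
two nets for which $\alpha_i=\alpha=h^k$. We get a smooth function
$B^*:=B(w^*)$, supported in a fixed shell, such that
\begin{equation}
  \label{e:Bstar}
\log|F(\zeta,B^*)|\geq\log|F(\zeta,0)|+mL-2,\qquad
\|\one_SR_{B^*}\one_S\|\leq h^{-k-C}.
\end{equation}
Also $\|B^*\|_{C^j}\leq C_jh^{k-(d+4)j}$ for all $j$.

We first extend the resolvent bound to $N$. By a Neumann series, $R^0$ and
$R^-$ remain $\mc O(h^{-C})$ after adding $B^*$. With these resolvents, and
the cutoffs from the proof of Proposition~\ref{p:sing}, put
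\[
A:=\big(\chi_-R^-\one_{|x|\leq r_4}+\chi_+R^0\one_{|x|>r_4}\big)\one_N.
\]
Then $(P_\theta+B^*-\zeta^2)A=\one_N-\one_SA'$, where $A$ and $A'$ are
$\mc O(h^{-C})$. Hence $R_{B^*}\one_N=A+R_{B^*}\one_SA'$. This identity and
its transpose give
\begin{equation}
  \label{e:resN}
\|\one_NR_{B^*}\one_N\|\leq h^{-k-C}.
\end{equation}

The linear part of~\eqref{e:Bphi} is $-(2\zeta^2+bh^2\Delta)\phi$. This
operator is elliptic, and its inverse on $\rr^d$ is $\mc O(h^\infty)$ away
from the diagonal. Let $\chi$ be a cutoff in the collar, equal to $1$ near
the shell containing $\supp B^*$, and put
\[
\phi^*:=-\chi(2\zeta^2+bh^2\Delta)^{-1}B^*.
\]
Then $\|\phi^*\|_{C^l}\leq h^{k-C}$ and
$\|B_{\phi^*}(\zeta)-B^*\|_\infty\leq h^{2k-C}$. For large $k$, the
bound~\eqref{e:resN} persists along the segment from $B^*$ to
$B_{\phi^*}(\zeta)$. Since $\Theta_B$ has rank $\mc O(h^{-d})$, (F4) gives
\[
\log|F(\zeta,B_{\phi^*}(\zeta))|=\log|F(\zeta,B^*)|+o(1).
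\]

It remains to make $\phi^*$ real. Put $\phi_s:=\Re\phi^*+s\Im\phi^*$. For
large $k$ we have $\|\phi_s\|_{C^l}\leq h^{d+2}$ when $|s|\leq h^{-d-3}$.
The function $u(s):=\log|F(\zeta,B_{\phi_s}(\zeta))|$ is subharmonic and at
most $Ch^{-d}$ in the upper half of this disc, and $|u(i)|\leq2h^{-d-2}$.
The semicircle has harmonic measure $\mc O(h^{d+3})$ as seen from $i$.
Therefore $u(s)\geq u(i)-1$ for some real $s$ in the disc.
By~\eqref{e:Bstar}, $\phi=\phi_s$ has the required properties.
\end{proof}

\subsection{Counting zeros}

A large value at one point is enough to produce many resonances.
%
\begin{prop}
  \label{p:zeros}
Assume that $K\neq\emptyset$. Fix $\eps\in(0,1/4)$, $l\geq2$, and a
function $\sigma(r)\to\infty$. For each large $r$ there is a real $\phi$,
compactly supported in the collar, such that $\|\phi\|_{C^l}\leq1/r$ and
\[
\sharp\{\rho\in\Res(\Delta_{g_\phi});\ |\rho-r|<\sigma(r)\}>r^{n-2\eps}.
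\]
\end{prop}
\begin{proof}
Put $h=1/r$ and $\mathsf N:=h^{-n+2\eps}$. We may assume that
$\sigma(r)\leq L$. We use the variable $z$ in the unit disc, defined by
$\zeta=1+h\sigma(r)z$. Let $f_0(z):=F(\zeta,0)$. If $f_0$ has more than
$\mathsf N$ zeros in the disc, we take $\phi=0$. Otherwise, write
$f_0=\mc B_0e^{H_0}$, where $\mc B_0$ is the Blaschke product of these
zeros. By (F1) and the maximum principle, $\Re H_0\leq Ch^{-d}$. By (F2) at
$z=i/2$ and Harnack's inequality, $|\Re H_0|\leq Ch^{-d}L$ for $|z|\leq3/4$.

Fix a small $\kappa>0$. By averaging, there is a point $z_0$ with
$\Im z_0=-\kappa$, $|\Re z_0|\leq\kappa$, and
$\log|\mc B_0(z_0)|\geq-C_\kappa\mathsf N$. Proposition~\ref{p:conformal}
applies at this point. It gives $\phi$ such that
$f_1(z):=F(\zeta,B_\phi(\zeta))$ satisfies
\begin{equation}
  \label{e:big}
\log|f_1(z_0)/f_0(z_0)|\geq h^{-n+\eps}.
\end{equation}

Suppose that $f_1$ also has at most $\mathsf N$ zeros in the disc. Write
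$f_1=\mc B_1e^{H_1}$ in the same way and put $H:=H_1-H_0$. Then
$|H'|\leq h^{-d-1}$ for $|z|\leq1/2$. In the region $\Im z\geq\kappa$, (F2)
and (F4) give $f_1/f_0=1+\mc O(h)$. All the zeros lie in $\Im z\leq0$, so
in that region we also have $|\log|\mc B_j||\leq C_\kappa\mathsf N$, and
hence $|\Re H|\leq C_\kappa\mathsf N$. Consequently
$|H'|\leq C_\kappa\mathsf N$ for $\Im z\geq2\kappa$, $|z|\leq1/2$.

We apply the two constants theorem in $\{|z|<1/2,\ \Im z<2\kappa\}$. The
circular part of the boundary has harmonic measure $\mc O(\kappa)$ as seen
from the points with $|z|\leq3\kappa$. Therefore
$|H'|\leq C_\kappa\mathsf Nh^{-C\kappa}$ for $|z|\leq3\kappa$, where $C$
does not depend on $\kappa$. It follows that
\[
\log|f_1(z_0)/f_0(z_0)|\leq-\log|\mc B_0(z_0)|+\Re H(z_0)
\leq C_\kappa h^{-n+2\eps-C\kappa}.
\]
If $C\kappa<\eps$, this contradicts~\eqref{e:big} for small $h$.
\end{proof}
%
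\begin{proof}[Proof of Theorem~\ref{t:generic}]
For an integer $m\geq3$, let $\mc U_m$ be the set of $\phi\in\mc X$ such
that either $g_\phi$ has empty trapped set, or there exists $r>m$ for which
the open disc $\{|\lambda-r|<\sigma(r)\}$ contains more than $r^{n-1/m}$
resonances of $\Delta_{g_\phi}$. The set $\mc U_m$ is open, because the
nontrapping condition is open and resonances depend continuously on the
metric.

The functions which vanish near $\partial N$ are dense in $\mc X$. If
$\phi_0$ is such a function, then $g_{\phi_0}$ is Euclidean in a smaller
collar. Either this metric is nontrapping, or Proposition~\ref{p:zeros}
applies to it with $\eps=1/(2m)$ and any $l$. In both cases $\phi_0$ lies in
the closure of $\mc U_m$. Thus $\mc U_m$ is dense, and the theorem holds for
all $\phi\in\bigcap_m\mc U_m$.
\end{proof}

\begin{thebibliography}{DyGa}

\bibitem[Ch]{Ch} T.~Christiansen, \emph{Several complex variables and the
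distribution of resonances in potential scattering}, Comm. Math. Phys.
\textbf{259} (2005), 711--728.

\bibitem[CH]{CH} T.~Christiansen and P.~Hislop, \emph{The resonance counting
function for Schr\"odinger operators with generic potentials}, Math. Res.
Lett. \textbf{12} (2005), 821--826.

\bibitem[Cu1]{Cu1} T.~Cunningham, \emph{Schr\"odinger operators with generic
potentials achieve maximal resonance density}, arXiv:2606.09358.

\bibitem[Cu2]{Cu2} T.~Cunningham, \emph{Distribution of zeros of holomorphic
functions and resonances in logarithmic regions for Schr\"odinger operators
on Euclidean space}, arXiv:2608.23306.

\bibitem[DN]{DN} T.-C.~Dinh and V.-A.~Nguyen, \emph{Distribution of
scattering resonances for generic Schr\"odinger operators}, arXiv:1709.06375.

\bibitem[DV]{DV} T.-C.~Dinh and D.-V.~Vu, \emph{Asymptotic number of
scattering resonances for generic Schr\"odinger operators}, Comm. Math. Phys.
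\textbf{326} (2014), 185--208.

\bibitem[DyGa]{DyGa} S.~Dyatlov and J.~Galkowski, \emph{Fractal Weyl laws and
wave decay for general trapping}, Nonlinearity \textbf{30} (2017), 4301--4343.

\bibitem[DG1]{DG1} S.~Dyatlov and C.~Guillarmou, \emph{Microlocal limits of
plane waves and Eisenstein functions}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{47} (2014), 371--448.

\bibitem[DG2]{DG2} S.~Dyatlov and C.~Guillarmou, \emph{Scattering phase
asymptotics with fractal remainders}, Comm. Math. Phys. \textbf{324} (2013),
425--444.

\bibitem[DyZa]{DyZa} S.~Dyatlov and J.~Zahl, \emph{Spectral gaps, additive
energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26}
(2016), 1011--1094.

\bibitem[DZ]{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of
scattering resonances}, Grad. Stud. Math. \textbf{200}, AMS, 2019.

\bibitem[Ga]{Ga} J.~Galkowski, \emph{The quantum Sabine law for resonances in
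transmission problems}, Pure Appl. Anal. \textbf{1} (2019), 27--100.

\bibitem[GP]{GP} S.~R.~Garcia and M.~Putinar, \emph{Complex symmetric
operators and applications II}, Trans. Amer. Math. Soc. \textbf{359} (2007),
3913--3931.

\bibitem[GS]{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations and
averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154}
(2001), 155--203.

\bibitem[HS]{HS} M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics
for randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342}
(2008), 177--243.

\bibitem[He]{He} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un
th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math.
Helv. \textbf{58} (1983), 453--502.

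\bibitem[Je]{Je} M.~J\'ez\'equel, \emph{Local and global trace formulae for
smooth hyperbolic diffeomorphisms}, J. Spectr. Theory \textbf{10} (2020),
185--249.

\bibitem[Ma]{Ma} A.~Martinez, \emph{Resonance free domains for non globally
analytic potentials}, Ann. Henri Poincar\'e \textbf{3} (2002), 739--756.

\bibitem[Pi]{Pi} G.~Pisier, \emph{Probabilistic methods in the geometry of
Banach spaces}, Lecture Notes in Math. \textbf{1206}, Springer, 1986,
167--241.

\bibitem[Sj1]{Sj1} J.~Sj\"ostrand, \emph{Geometric bounds on the density of
resonances for semiclassical problems}, Duke Math. J. \textbf{60} (1990),
1--57.

\bibitem[Sj2]{Sj2} J.~Sj\"ostrand, \emph{Eigenvalue distribution for
non-self-adjoint operators with small multiplicative random perturbations},
Ann. Fac. Sci. Toulouse Math. \textbf{18} (2009), 739--795.

\bibitem[Sj3]{Sj3} J.~Sj\"ostrand, \emph{Weyl law for semi-classical
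resonances with randomly perturbed potentials}, M\'em. Soc. Math. Fr.
\textbf{136} (2014).

\bibitem[SZ1]{SZ1} J.~Sj\"ostrand and M.~Zworski, \emph{Complex scaling and
the distribution of scattering poles}, J. Amer. Math. Soc. \textbf{4} (1991),
729--769.

\bibitem[SZ2]{SZ2} J.~Sj\"ostrand and M.~Zworski, \emph{Fractal upper bounds
on the density of semiclassical resonances}, Duke Math. J. \textbf{137}
(2007), 381--459.

\bibitem[Zw1]{Zw1} M.~Zworski, \emph{Distribution of poles for scattering on
the real line}, J. Funct. Anal. \textbf{73} (1987), 277--296.

\bibitem[Zw2]{Zw2} M.~Zworski, \emph{Sharp polynomial bounds on the number of
scattering poles of radial potentials}, J. Funct. Anal. \textbf{82} (1989),
370--403.

\bibitem[Zw3]{Zw3} M.~Zworski, \emph{Semiclassical analysis}, Grad. Stud.
Math. \textbf{138}, AMS, 2012.

\end{thebibliography}

\end{document}
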